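\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}\def\cO{\mathcal{O}}\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}\def\cV{\mathcal{V}}
\def\fg{\mathfrak{g}}\def\fs{\mathfrak{s}}
\DeclareMathOperator{\Sch}{Sch}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
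\DeclareMathOperator{\conv}{conv}

\title{Schwartz spaces in the analytic Langlands correspondence: the complex case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple complex algebraic group and $C$ a complex projective curve of genus at least two. The moduli stack of $G$-bundles on $C$ carries two Schwartz spaces of half-densities. One is built from test sections on charts of the stack. The other consists of the half-densities whose derivatives under the quantum Hitchin system are all square integrable. We prove that orbital integration maps the first space onto the second, as conjectured by Braverman and Kazhdan (Proc.\ ICM, 2022). We also identify the image with the space of rapidly decreasing eigenfunction series. The proof combines a resolvent, obtained by contracting the global nilpotent cone, with a Bernstein--Sato type polynomial that does not depend on the oper.
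\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}\label{sec:main}

Let $C$ be a smooth connected projective curve over $\C$ of genus $g\ge2$, and $G$ a connected simple complex algebraic group, of any isogeny type. Let $\cB$ be a connected component of the stack of $G$-bundles on $C$. Write $\omega$ for its canonical bundle and fix a square root $\omega^{1/2}$. For a holomorphic line bundle $L$, let $|L|$ be the smooth line bundle obtained by taking the usual absolute values of the transition functions. Thus half-densities are sections of $|\omega|$.

A bundle is \emph{very stable} if it has no nonzero nilpotent Higgs field. Such bundles form a dense open substack of $\cB$. Let $L^2$ be the space of square integrable half-densities on it. Let $\cD$ be the commutative algebra of global differential operators on $\omega^{1/2}$ \cite{BD}, and put $\cA=\cD\otimes\overline{\cD}$. The \emph{analytic Schwartz space} is
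\[
\Sch=\{u \text{ smooth on the very stable locus}\mid au\in L^2\text{ for all }a\in\cA\}.
\]

The stack $\cB$ is an increasing union of open substacks $[Z/H]$, where $Z$ is a smooth quasi-projective variety and $H$ is a general linear group. We call $\pi\colon Z\to\cB$ a \emph{chart} and put $\cL=\omega_Z\otimes\pi^*\omega^{-1/2}$. A \emph{test section} is an element of $C_c^\infty(Z,|\cL|^2)$. The \emph{geometric Schwartz space} $\cS$ is the direct limit over charts of the separated $H$-coinvariants of these spaces \cite[Section 2]{BK}. The \emph{orbital integral} of a test section $f$ is the half-density
\[
\iota f(E)=\int_{\pi^{-1}(E)}f .
\]
The orbit $\pi^{-1}(E)$ need not be closed, so this integral is improper.

Our main theorem compares the two spaces. In it, $\Delta\in\cA$ is the nonnegative operator defined in \eqref{eq:Delta}.

\begin{theorem}\label{thm:main}
Orbital integrals converge absolutely almost everywhere, and the following hold.
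\begin{enumerate}
\item We have $\iota(\cS)=\Sch$.
\item There is an orthonormal basis $(\psi_j)$ of $L^2$ consisting of eigenvectors of $\cA$ in $\Sch$, with $\Delta\psi_j=\lambda_j\psi_j$ and $\lambda_j\to\infty$. Moreover,
\[
\iota(\cS)=\Big\{\sum_jc_j\psi_j\ \Big|\ \sum_j(1+\lambda_j)^{2m}|c_j|^2<\infty\text{ for all }m\Big\}.
\]
\end{enumerate}
\end{theorem}

Part (1) was conjectured by Braverman and Kazhdan \cite[Conjecture 6.3(3)]{BK}. The description in (2) was predicted by Etingof, Frenkel and Kazhdan \cite[Section 2.13]{EFK4}, who introduced a Schwartz space defined by $\cA$ in \cite{EFK1}.

The closest earlier results concern bundles of rank two. Braverman, Kazhdan and Polishchuk \cite{BKP} proved in that case that orbital integrals converge and are smooth on the very stable locus. They record both the coincidence of the two Schwartz spaces and the inclusion $\iota(\cS)\subset L^2$ as conjectural. Kazhdan and Polishchuk \cite{KP} study this inclusion over non-Archimedean fields. For $\mathrm{PGL}_2$, the spectral problem in genus zero is treated in \cite{EFK1,EFK3,AT}, and Polishchuk \cite{Po} proved that Hecke operators are compact in every genus. We do not use Hecke operators. We also do not address the injectivity of $\iota$, or the question of which opers occur in the spectrum.

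The hard inclusion is $\Sch\subset\iota(\cS)$. An element of $\Sch$ may be singular where very stability fails, and these singularities have to be produced by integrating a smooth section over non-closed orbits. We deduce the inclusion from two theorems. The first lifts the resolvent of $\Delta$ to test sections with a fixed support. Below, $\|\cdot\|_{s,h}$ is the Sobolev norm of order $s$ in which each derivative is weighted by $h$.

\begin{theorem}\label{thm:resolvent}
There are a chart $Z$ whose image contains all stable bundles in $\cB$, a relatively compact semialgebraic open set $O\subset Z$ with $HO=Z$, and numbers $s_0,\lambda_*\ge1$ with the following property. Let $\cE$ be the Fr\'echet space of test sections supported in $\overline O$. For each $\lambda=h^{-2d}\ge\lambda_*$, where $2d$ is the order of $\Delta$, there is a linear map $R_\lambda\colon\cE\to\cE$ such that
\[
(1+\Delta/\lambda)\,\iota R_\lambda f=\iota f,\qquad
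\|R_\lambda f\|_{s+2d,h}\le C_s\|f\|_{s,h}\quad(s\ge s_0).
\]
The constants $C_s$ do not depend on $\lambda$.
\end{theorem}

The second theorem says that uniform moderate growth already forces square integrability, with room to spare. Let $\Omega$ be a sufficiently small nonempty affine open subset of the moduli space of very stable bundles (see Section \ref{sec:hitchin}). Let $X\supset\Omega$ be a smooth projective compactification whose boundary is a simple normal crossing divisor. Let $\rho\le1$ be the norm of an equation of the boundary, for some smooth metric.

\begin{theorem}\label{thm:growth}
There is $\eta>0$ with the following property. Let $N\ge0$, and let $u$ be a smooth half-density on $\Omega$ such that $\rho^Nau\in L^2$ for all $a\in\cA$.
\begin{enumerate}
\item For every logarithmic differential operator $P$ on $X$, there are finitely many $a_\nu\in\cA$, independent of $u$, such that
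\[
|Pu|\le\rho^{2\eta-1}\sum_\nu\|\rho^Na_\nu u\|.
\]
In particular, $au\in L^2$ for all $a\in\cA$.
\item If $u'$ satisfies the same hypothesis, then $(au,u')=(u,a^*u')$ for all $a\in\cA$. Here $a^*$ is the formal adjoint of $a$.
\end{enumerate}
\end{theorem}

The next consequence requires no growth condition. It is proved in Section \ref{sec:final}.

\begin{corollary}\label{cor:eigen}
Every single-valued smooth eigenvector of $\cA$ on a nonempty Zariski open subset of the very stable locus is the orbital integral of a test section.
\end{corollary}

\subsection{Outline of the proof}

We first show that $\iota(\cS)\subset\Sch$. The norm of $\iota f$ is an integral over $Z\times_\cB Z$ against a form $|\sigma|^2$. We prove that $\sigma$ has no pole on a compactification relative to $Z\times Z$. As in \cite{ELM}, the order along a divisor is read off from a generic arc. It is then bounded by Riemann--Roch on $C$, using the fact that affine Schubert varieties have canonical singularities.

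To prove Theorem \ref{thm:resolvent}, we lift $\Delta$ to an operator on $Z$ that is elliptic away from the nilpotent cone $\cN\subset T^*Z$. A parametrix solves the resolvent equation up to an error concentrated at high frequencies near $\cN$. Since $\iota$ is $H$-invariant, each piece of the error may be moved by an element of $H$. We choose these elements so that they shorten nilpotent covectors. On a Sobolev space of high order the moved error has small norm, and a Neumann series removes it. Positive weights on conormal directions are used in \cite[Section 5.2]{ST} to remove normal derivatives of high order from coinvariants when there are finitely many orbits, and our contraction is a microlocal form of that technique. The norm estimate is of the kind used for transfer operators in \cite{FRS}.

An argument going back to Lax \cite{La} then gives an eigenbasis inside $\iota(\cS)$. These eigenfunctions are fibre integrals, so their holomorphic exponents along the boundary of $\Omega$ are real, as in Barlet's expansions \cite{Ba}. Square integrability of orbital integrals shows that they exceed $-1/2$. On the other hand, the indicial polynomial depends rationally on the oper, and the spectrum is Zariski dense in the space of opers viewed as a real variety. Hence the indicial polynomial is constant. Theorem \ref{thm:growth} follows by integrating ordinary differential equations, as one does for matrix coefficients \cite{CM}.

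Finally, we split $u\in\Sch$ into dyadic spectral pieces and cut each piece off near the boundary. Theorem \ref{thm:growth} makes the discarded part small. Theorem \ref{thm:resolvent} lets us smooth the result and iterate.

Section \ref{sec:reduction} deduces Theorem \ref{thm:main} from the other two theorems and from the basic properties of orbital integrals, which are established in Section \ref{sec:orbital}. Theorem \ref{thm:resolvent} is proved in Section \ref{sec:resolvent} and Theorem \ref{thm:growth} in Section \ref{sec:growth}. A lemma on integration by parts is proved in the Appendix.

\subsection{Notations}

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2$. We fix a maximal torus and a Borel subgroup $T\subset B\subset G$, with Weyl group $W$. A Higgs field on $E$ is a section of $\fg_E\otimes\omega_C$, that is, a cotangent vector to $\cB$ at $E$.

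Sobolev norms are used only on a fixed compact subset of $Z$. We embed a neighbourhood of it in a closed Riemannian manifold with nonnegative Laplacian $\Delta_0$, trivialize $|\cL|^2$, and put $\|f\|_{s,h}=\|(1+h^2\Delta_0)^{s/2}f\|_{L^2}$. For $s\ge0$ and $h\le1$,
\begin{equation}\label{eq:norms}
h^s\|f\|_{s,1}\le\|f\|_{s,h}\le\|f\|_{s,1}.
\end{equation}

In local coordinates $z_1,\dots,z_n$ on $X$ in which the boundary is $z_1\cdots z_q=0$, we put $\vartheta_i=z_i\partial_i$. A differential operator is \emph{logarithmic} if it is locally a polynomial, with coefficients smooth on $X$, in $\vartheta_i$ $(i\le q)$, $\partial_i$ $(i>q)$ and their conjugates. Pointwise bounds refer to a smooth metric on $|\omega_X|$. Thus a half-density that is $O(\rho^{\eta-1})$ lies in $L^2$. We write $L_\xi$ for the Lie derivative along $\xi$.

\section{Reduction}\label{sec:reduction}

\subsection{The quantum Hitchin system}\label{sec:hitchin}

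Put $n=\dim\cB$, and write $\Diff$ for algebraic differential operators on $\omega^{1/2}$. We use the following known results, both recalled in \cite[Section 1.3]{EFK2}.

\begin{theorem}\label{thm:known}\
\begin{enumerate}
\item {\rm(\cite[Theorem 3.3.2]{BD})} The algebra $\cD$ is a polynomial ring $\C[D_1,\dots,D_n]$. The symbols of the $D_i$ are the components of the Hitchin map. Their common zeros are the nilpotent Higgs fields.
\item {\rm(\cite{AGKRRV}, \cite{FR})} For every complex point $\chi$ of the space of opers $\Op=\Spec\cD$, the twisted $D$-module $\cV_\chi=\Diff\otimes_\cD\C_\chi$ on $\cB$ has regular singularities and is irreducible.
\end{enumerate}
\end{theorem}

The transposition $a\mapsto a^t$ preserves $\cD$ \cite{EFK1}, so $a\mapsto a^*=\overline{a^t}$ exchanges $\cD$ and $\overline\cD$. Let $d_i$ be the order of $D_i$, let $d$ be a common multiple of the $d_i$, and put
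\begin{equation}\label{eq:Delta}
\Delta=\sum_{i=1}^n(D_i^*D_i)^{d/d_i}.
\end{equation}
This operator is elliptic on the very stable locus.

The very stable bundles whose automorphism group is the centre of $G$ are dense in $\cB$. Their coarse moduli space is a smooth variety, to which $\omega^{1/2}$ descends \cite[Section 1.1]{EFK2}. On each of its cotangent spaces, the symbols of the $D_i$ form a homogeneous system of parameters. Hence, for every small enough affine open subset $\Omega$, the ring $\cO(T^*\Omega)$ has a finite homogeneous basis over the subring generated by $\cO(\Omega)$ and these symbols. We fix such an $\Omega$. Lifting the basis gives operators $e_1,\dots,e_r$ with
\begin{equation}\label{eq:free}
\Diff(\Omega)=\bigoplus_{j=1}^r(\cO(\Omega)\otimes\cD)\,e_j ,
\end{equation}
where functions act by multiplication on the left and $\cD$ acts by multiplication on the right.

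\subsection{Eigenfunctions}

The following is proved in Section \ref{sec:orbital}.

\begin{proposition}\label{prop:orbital}
Orbital integrals converge absolutely almost everywhere. The space $\iota(\cS)$ is an $\cA$-stable subspace of $\Sch$, and $(au,u')=(u,a^*u')$ for $u,u'\in\iota(\cS)$ and $a\in\cA$.
\end{proposition}

The next proposition uses only this and Theorem \ref{thm:resolvent}, so it is available in the proof of Theorem \ref{thm:growth}.

\begin{proposition}\label{prop:basis}
The operator $\Delta$ is essentially self-adjoint on $\iota(\cS)$. The space $L^2$ has an orthonormal basis $(\psi_j)$ of eigenvectors of $\cA$ lying in $\iota(\cE)$, and the eigenvalues $\lambda_j$ of $\Delta$ tend to infinity.
\end{proposition}

\begin{proof}
The space $\iota(\cE)$ contains $C_c^\infty(\Omega)$, so it is dense in $L^2$. On $\iota(\cS)$ the operator $\Delta$ is symmetric and nonnegative, and $1+\Delta/\lambda$ has dense range for $\lambda\ge\lambda_*$. Hence its closure, again written $\Delta$, is self-adjoint. Putting $S_\lambda=(1+\Delta/\lambda)^{-1}$, we have
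\begin{equation}\label{eq:intertwine}
S_\lambda\iota=\iota R_\lambda .
\end{equation}

Fix $\lambda$ and a large $s$, and let $\cE^s$ be the completion of $\cE$ for $\|\cdot\|_{s,1}$. The map $\iota\colon\cE\to L^2$ is continuous for the supremum norm, by comparison with a nonnegative test section that is positive on $\overline O$. So it extends to $\cE^s$. The operator $R_\lambda$ gains $2d$ derivatives, so it is compact on $\cE^s$.

Given $c>0$, write $\cE^s=F\oplus F'$, where $F$ is the sum of the generalized eigenspaces of $R_\lambda$ for eigenvalues of modulus at least $c$, and $\|R_\lambda^k|_{F'}\|=O(c^k)$. The space $F$ is finite-dimensional, and $F\subset\cE$ because $F=R_\lambda F$. Let $\Pi_c$ be the spectral projection of $S_\lambda$ for $(c,1]$. By \eqref{eq:intertwine}, $\Pi_c$ kills $\iota F'$ and preserves $\iota F$. Thus $\Pi_c\iota F$ is dense in $\Pi_cL^2$, and so $\Pi_cL^2\subset\iota F$.

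Since $S_\lambda$ is injective, it follows that $\Delta$ has discrete spectrum and that its eigenspaces lie in $\iota(\cE)$. On each eigenspace $\cA$ acts by commuting normal operators.
\end{proof}

Let $\chi_j\in\Op$ be the character by which $\cD$ acts on $\psi_j$. Then $D_i^*\psi_j=\overline{\chi_j(D_i)}\psi_j$ and $|\chi_j(D_i)|^{2d/d_i}\le\lambda_j$. Hence the eigenvalue of any fixed $a\in\cA$ on $\psi_j$ grows at most polynomially in $\lambda_j$.

\subsection{Reduction to Theorems \ref{thm:resolvent} and \ref{thm:growth}}\label{sec:deduce}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorems \ref{thm:resolvent} and \ref{thm:growth}]
Let $\cH^m$ be the domain of $(1+\Delta)^m$, with norm $|u|_m=\|(1+\Delta)^mu\|$, and put $\cH^\infty=\bigcap_m\cH^m$. This is the space of series in part (2). We have $\iota(\cS)\subset\Sch$ by Proposition \ref{prop:orbital}. If $u$ satisfies the hypothesis of Theorem \ref{thm:growth}, then $(\Delta^mu,\psi_j)=\lambda_j^m(u,\psi_j)$ for all $m$, and so $u\in\cH^\infty$. In particular $\Sch\subset\cH^\infty$. It remains to prove $\cH^\infty\subset\iota(\cE)$.

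Put $\Lambda_k=2^k\lambda_*$. Write $u\in L^2$ as $\sum_{k\ge0}u_k$, where $u_0$ is the component with $\lambda_j\le\Lambda_0$ and, for $k\ge1$, $u_k$ is the component with $\Lambda_{k-1}<\lambda_j\le\Lambda_k$. Set
\[
v_k=(1+\Delta/\Lambda_k)^ku_k .
\]
Then $u_k=S_{\Lambda_k}^kv_k$ and $\|v_k\|\le2^k\|u_k\|$. So for each $a\in\cA$ there are constants with $\|av_k\|\le C\Lambda_k^{c}\|u_k\|$.

Choose a smooth function $\kappa$ with values in $[0,1]$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Put $\kappa_\epsilon=\kappa(\rho/\epsilon)$. Theorem \ref{thm:growth}(1) gives
\begin{equation}\label{eq:cut}
\|(1-\kappa_\epsilon)v_k\|\le C\epsilon^\eta\Lambda_k^{c}\|u_k\|,\qquad
p(\kappa_\epsilon v_k)\le C_p(\Lambda_k/\epsilon)^{c_p}\|u_k\|.
\end{equation}
Here $p$ is any continuous seminorm on the space $\cS(\Omega)$ of Schwartz half-densities on the Nash manifold $\Omega$, that is, of smooth half-densities on $X$ that are flat along the boundary. Take $\epsilon_k=\epsilon_*\Lambda_k^{-M}$, with $M$ so large and $\epsilon_*$ so small that the first bound in \eqref{eq:cut} is at most $4^{-k-1}\|u_k\|$. Define
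\[
Ju=\sum_{k\ge0}S_{\Lambda_k}^k\big((1-\kappa_{\epsilon_k})v_k\big).
\]
Then $\|J\|\le1/3$, so $1-J$ is invertible on $L^2$.

We claim that $J\cH^m\subset\cH^{m+1}$ for every integer $m\ge0$. Each term of the series lies in $\cH^\infty$, since $v_k$ and $\kappa_{\epsilon_k}v_k$ lie in $\iota(\cS)$. For $k>m$, the $\cH^{m+1}$-norm of the $k$th term is at most
\[
\Lambda_k^{m+1}4^{-k-1}\|u_k\|\le C_m2^{-k}|u|_m .
\]
This proves the claim. Consequently every element of $\cH^\infty$ has the form
\[
(1-J)u=\sum_kS_{\Lambda_k}^kw_k,\qquad w_k=\kappa_{\epsilon_k}v_k,
\]
with $u\in\cH^\infty$.

By \eqref{eq:cut}, $\Lambda_k^mw_k\to0$ in $\cS(\Omega)$ for every $m$. Hence $\Lambda_k^{m_k}w_k\to0$ for some sequence $m_k\to\infty$. Integration along the fibres of a surjective Nash submersion is a continuous surjection on Schwartz sections \cite[Theorem B.2.4]{AG}. We apply this to $O\cap\pi^{-1}\Omega\to\Omega$. Null sequences lift along surjections of Fr\'echet spaces, so there are $f_k\in\cE$ with $\iota f_k=w_k$ and $\Lambda_k^{m_k}f_k\to0$. By Theorem \ref{thm:resolvent} and \eqref{eq:norms},
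\[
\|R_{\Lambda_k}^kf_k\|_{s,1}\le\Lambda_k^{s/2d}C_s^k\|f_k\|_{s,1}.
\]
The factor $C_s^k$ is bounded by a fixed power of $\Lambda_k$. Therefore $f=\sum_kR_{\Lambda_k}^kf_k$ converges in $\cE$, and $\iota f=(1-J)u$ by \eqref{eq:intertwine}.
\end{proof}

\section{Preliminaries on orbital integrals}\label{sec:orbital}

\subsection{Square integrability}

We need one fact about the Schubert varieties $\overline{\Gr}^\nu$ in the affine Grassmannian $G((t))/G[[t]]$.

\begin{theorem}[\cite{BD,Fa}; see \cite{BK}]\label{thm:schubert}
The variety $\overline{\Gr}^\nu$ is Gorenstein and has canonical singularities. The square of its canonical bundle is the inverse of the determinant line bundle, whose fibre at $\gamma$ is the relative determinant of the lattices $\mathrm{Ad}(\gamma)\fg[[t]]$ and $\fg[[t]]$.
\end{theorem}

This isomorphism is $G[[t]]$-equivariant, because $G[[t]]$ has no nontrivial characters.

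Fix a chart $Z$ and put $Z^{(2)}=Z\times_\cB Z\cong Z\times H$. The canonical bundle of $Z^{(2)}$ is the pullback of $\cL\boxtimes\cL$. Choose a smooth variety $V$, proper over $Z\times Z$, that contains $Z^{(2)}$ as a dense open subset. A local frame of $\cL\boxtimes\cL$ defines a rational top form $\sigma$ on the corresponding part of $V$.

\begin{lemma}\label{lem:nopole}
For every prime divisor $Y\subset V\setminus Z^{(2)}$ we have $\ord_Y\sigma+1\ge g-1$. In particular, $\sigma$ is regular.
\end{lemma}

\begin{proof}
\emph{Step 1: a generic arc.}
Choose \'etale coordinates $x_0,x_1,\dots$ at the generic point of $Y$ with $Y=\{x_0=0\}$. Let $k$ be an algebraic closure of the field of rational functions in variables $x_{ij}$, where $j\ge0$ and $(i,j)\ne(0,0)$. Put $x_{00}=0$ and $F=k((t))$. There is an arc $\alpha\colon\Spec k[[t]]\to V$ with $x_i=\sum_jx_{ij}t^j$, centred at the generic point of $Y$. It maps $\Spec F$ to the generic point of $V$.

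A derivation $\delta$ of $k$ over $\C$ gives a tangent vector $\delta\alpha\in\alpha^*T_V$. The values $\delta x_{ij}$ can be prescribed freely. So these vectors form exactly the $k[[t]]$-lattice $\Theta$ spanned by $t\partial_0,\partial_1,\partial_2,\dots$. The order of $\sigma$ on a basis of $\Theta$ is $\ord_Y\sigma+1$.

The two projections of $\alpha$ to $Z$ give $G$-bundles $E_1,E_2$ on $C_{k[[t]]}$ and an isomorphism $\gamma$ between them over $F$. Let $\fg_i$ be the $t$-adic completion of the adjoint bundle of $E_i$, viewed as a sheaf on $C_k$. We use $\gamma$ to identify $\fg_1[1/t]$ with $\fg_2[1/t]$, and call this sheaf $\fg_F$. We have $H^0(\fg_F)=0$, since the generic bundle has finite automorphism group. Let $\Theta_i$ be the pullback of $T_Z$ along the $i$th projection of $\alpha$. The Kodaira--Spencer map $\Theta_i\to H^1(\fg_i)$ is surjective, because $\pi$ is smooth.

Cover $C_k$ by affine open sets $U$ over which the completions of both bundles are trivial. Then $\gamma$ is given by elements $\gamma_U\in G(\cO(U)((t)))$. Extend each $\delta$ by letting it kill $\cO_C$ and $t$. Let $\fs\subset\fg_F$ be the $\cO_{C_k}$-submodule generated by $\fg_1$, $\fg_2$ and all the sections $\delta(\gamma_U)\gamma_U^{-1}$. Changing the trivializations changes these sections by sections of $\fg_1+\fg_2$, so $\fs$ is well defined. The Kodaira--Spencer cocycles of the two components of $\delta\alpha$ differ by the coboundary of $(\delta(\gamma_U)\gamma_U^{-1})_U$. Therefore
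\begin{equation}\label{eq:Theta}
\Theta\subset\Theta':=\ker\big(\Theta_1\oplus\Theta_2\to H^1(\fs)\big),
\end{equation}
where the map is the difference of the Kodaira--Spencer maps.

\emph{Step 2: degrees.}
Let $\nu$ be the relative position of $E_1$ and $E_2$ at the generic point of $C_k$. Then $\gamma$ defines a section of the bundle over $C_k$ with fibre $\overline{\Gr}^\nu$ associated with $E_2$. If $\nu=0$, then $\gamma$ is an isomorphism over $k[[t]]$ and $\alpha$ is an arc in $Z^{(2)}$, which is false. So $\ell:=\dim\Gr^\nu\ge1$.

Take a $G[[t]]$-equivariant resolution of $\overline{\Gr}^\nu$ that is an isomorphism over $\Gr^\nu$. Since $C_k$ is a smooth curve, the section lifts to the associated bundle of resolutions. Let $\widetilde Q$ be the pullback to $C_k$ of the vertical tangent bundle. The differential of the resolution embeds $\widetilde Q$ in $\fg_F/\fg_1$. Its image contains the image of $\fg_2$, by equivariance, and agrees with it generically. It also contains each $\delta(\gamma_U)\gamma_U^{-1}$, as one sees by applying $\delta$ to the lifted section. Hence $Q_1=\fs/\fg_1$ is a subsheaf of $\widetilde Q$ of full rank $\ell$, and $\fs/(\fg_1+\fg_2)$ is a torsion sheaf. In particular, the map in \eqref{eq:Theta} is surjective.

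Let $e$ be the degree of the pullback of the determinant line bundle to $C_k$. The relative canonical divisor of the resolution is effective by Theorem \ref{thm:schubert}, and it does not contain the lifted section. Thus $\deg Q_1\le\deg\widetilde Q\le e/2$. Exchanging $E_1$ and $E_2$ preserves $\fs$ and $\ell$, and inverts the relative determinant. So $Q_2=\fs/\fg_2$ has rank $\ell$ and degree at most $-e/2$. By Riemann--Roch,
\begin{equation}\label{eq:RR}
\chi(C_k,Q_1)+\chi(C_k,Q_2)\le-2(g-1)\ell .
\end{equation}

\emph{Step 3: comparison of lattices.}
Fix bases of the determinant lines of $\Theta_1[1/t]$, $\Theta_2[1/t]$ and $H^1(\fg_F)$. They determine one for $\Theta[1/t]$, through the exact sequence
\[
0\to\Theta[1/t]\to(\Theta_1\oplus\Theta_2)[1/t]\to H^1(\fg_F)\to0.
\]
Suppose that a $k$-vector space $A$ is mapped to one of these four spaces by $\varphi$, with finite-dimensional kernel and with image lying between two lattices. Put
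\[
\vol A=\dim\ker\varphi+\dim(\varphi(A)/L)-\ord\det L,
\]
where $L$ is any lattice in $\varphi(A)$. If $A$ is a finitely generated $k[[t]]$-module and $\varphi$ is its localization, then its determinant has order $-\vol A$. The pullback of $\omega^{-1}$ along $E_i$ is $\det H^1(\fg_i)$. Therefore
\[
\ord_Y\sigma+1=\sum_{i=1,2}\Big(\vol\Theta_i-\tfrac12\vol H^1(\fg_i)\Big)-\vol\Theta .
\]
By \eqref{eq:Theta} and the surjectivity found in Step 2,
\[
\vol\Theta\le\vol\Theta'=\vol\Theta_1+\vol\Theta_2-\vol H^1(\fs).
\]
The exact sequence $0\to H^0(Q_i)\to H^1(\fg_i)\to H^1(\fs)\to H^1(Q_i)\to0$ gives
\[
\vol H^1(\fs)-\vol H^1(\fg_i)=-\chi(C_k,Q_i).
\]
Combining the last three displays with \eqref{eq:RR}, we obtain $\ord_Y\sigma+1\ge(g-1)\ell$.
\end{proof}

For nonnegative test sections, Tonelli's theorem gives
\begin{equation}\label{eq:pairing}
\int_\Omega\iota f\cdot\iota f'=c\int_{Z^{(2)}}f\boxtimes f',
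\end{equation}
where $c^{-1}$ is the order of the centre of $G$. By Lemma \ref{lem:nopole}, the integrand on the right extends to a smooth compactly supported density on $V$. Every test section is dominated by a nonnegative one. Hence orbital integrals converge absolutely almost everywhere, $\iota(\cS)\subset L^2$, and \eqref{eq:pairing} holds for all test sections.

\subsection{Integration by parts}

Let $Y$ be a simple normal crossing divisor in a complex manifold. We call a smooth density on the complement of $Y$ \emph{admissible} if, on a polydisc around each point, with $Y=\{z_1\cdots z_q=0\}$, its coefficient lies in $(z_1\cdots z_q)^{-m}\cG$ for some $m$ and some space $\cG$ of the following kind:
\begin{itemize}
\item $\cG$ is a $C^\infty$-module of locally integrable functions that are smooth off $Y$;
\item $\cG$ is stable under $\bar\vartheta_i$ for $i\le q$;
\item $\mathbf b(\bar\vartheta_i)\cG\subset\bar z_i\cG$ for $i\le q$, for some nonzero polynomial $\mathbf b$ whose roots are real and greater than $-1$.
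\end{itemize}
For example, $\cG=C^\infty$ is allowed, with $\mathbf b(x)=x$. The next lemma, proved in the Appendix, says that such densities produce no boundary terms.

\begin{lemma}\label{lem:stokes}
Let $v_j$ be finitely many admissible densities with relatively compact supports, and let $\xi_j$ be meromorphic vector fields with poles in $Y$. If $w=\sum_jL_{\xi_j}v_j$ is integrable, then $\int w=0$.
\end{lemma}

Let $a\in\cD$. On an affine open subset of $Z$, the operator $a^t$ is represented by an algebraic differential operator of the same order on $\pi^*\omega^{1/2}$. Its transpose $\tilde a$ acts on $\cL$, and hence on $|\cL|^2=\cL\otimes\overline\cL$. We call $\tilde a$ a \emph{lift} of $a$.

\begin{proof}[Proof of Proposition \ref{prop:orbital}]
Let $f$ and $f'$ be supported in affine open sets $Z',Z''\subset Z$. We claim that
\begin{equation}\label{eq:symm}
\int_\Omega\iota(\tilde af)\,\iota f'=\int_\Omega\iota f\;\iota(\widetilde{a^t}f').
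\end{equation}
Let $V'\subset Z^{(2)}$ be the open set lying over $Z'\times Z''$ and over $\Omega$. On $V'$, the density
\[
w=\tilde af\boxtimes f'-f\boxtimes\widetilde{a^t}f'
\]
is a finite sum of terms $L_\xi(Pf\boxtimes P'f')$. Here $\xi$ is an algebraic vector field on $V'$, and $P,P'$ are algebraic differential operators defined over $\Omega$.

Indeed, this holds for every $a\in\Diff(\Omega)$. Two lifts of $a$ differ by a sum of operators $L_\xi\circ P$ with $\xi$ vertical, and then $(\xi,0)$ is tangent to $V'$. So the assertion does not depend on the lifts. It is clear for functions, and it is stable under products. For a vector field on $\Omega$ with lifts $\xi',\xi''$, it is the Leibniz rule for $(\xi',\xi'')$.

Blow up $V$ so that the complement of $V'$ is a simple normal crossing divisor. The form $\sigma$ stays regular. Hence each $Pf\boxtimes P'f'$ is a sum of smooth compactly supported densities multiplied by rational functions that are regular on $V'$, and so it is admissible. Now \eqref{eq:symm} follows from \eqref{eq:pairing} and Lemma \ref{lem:stokes}.

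If $f'$ is supported over the very stable locus, then $\iota(\widetilde{a^t}f')=a^t\iota f'$. Such $\iota f'$ span all test half-densities on that locus. So \eqref{eq:symm} shows that $a\iota f=\iota(\tilde af)$ there, as distributions. By partitions of unity and complex conjugation, $\iota(\cS)$ is $\cA$-stable and $(au,u')=(u,a^*u')$ on it. Finally, $\Delta^m\iota f\in L^2$ for all $m$, so $\iota f$ is smooth on the very stable locus by elliptic regularity.
\end{proof}

\begin{remark}
In \cite{BKP}, test sections are rapidly decreasing instead of compactly supported. Such sections pull back to rapidly decreasing sections on $V$, so \eqref{eq:pairing} and \eqref{eq:symm} extend to them by continuity. Their orbital integrals therefore lie in $\Sch$, and Theorem \ref{thm:main} holds for this definition too.
\end{remark}

\section{Nilpotent Higgs fields and the resolvent}\label{sec:resolvent}

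\subsection{Degeneration within a bounded substack}

Fix a regular dominant coweight and let $\theta$ be a large multiple of it. Let $\cU\subset\cB$ be the open substack of bundles whose Harder--Narasimhan type lies in the convex hull $\conv(W\theta)$. It is of finite type and contains all stable bundles in $\cB$. The choice of parabolic subgroup in the next proof follows \cite{DG}.

\begin{lemma}\label{lem:degenerate}
If $\theta$ is large enough, then for every $E\in\cU$ and every nilpotent Higgs field $\phi$ on $E$, there is a family of Higgs bundles over $\mathbb A^1$ with the following properties. Its nonzero fibres are isomorphic to $(E,\phi)$. Its zero fibre is $(E_0,0)$, where $E_0$ lies in $\cU$ and is induced from a $T$-bundle.
\end{lemma}

\begin{proof}
Call a Borel reduction of $E$ \emph{adapted} if $\phi$ takes values in its nilradical. Adapted reductions exist: $E$ is generically trivial, a nilpotent element of $\fg(\C(C))$ lies in the nilradical of a rational Borel subalgebra, and generic reductions extend over $C$. Contracting $B$ to $T$ by a regular dominant cocharacter degenerates $(E,\phi)$ to $(E_0,0)$. The Harder--Narasimhan type of $E_0$ is the dominant conjugate of the degree of the reduction. So we need an adapted reduction whose degree lies in $\conv(W\theta)$.

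Let $\mu$ be the Harder--Narasimhan type of $E$. Let $P$ be the standard parabolic subgroup whose Levi subgroup $M$ has the simple roots $\alpha$ with $\langle\alpha,\mu\rangle\le2g-2$. The Harder--Narasimhan reduction induces a reduction of $E$ to $P$. The bundle $(\fg/\mathfrak p)_E\otimes\omega_C$ is filtered by semistable bundles of negative slope, so it has no sections. Hence $\phi$ takes values in $\mathfrak p$ and induces a nilpotent Higgs field on the associated $M_{\rm ad}$-bundle.

The Harder--Narasimhan type of this $M_{\rm ad}$-bundle is bounded independently of $E$ and $\theta$. Such nilpotent Higgs bundles therefore form a stack of finite type. Those admitting an adapted reduction of a given degree form a constructible subset. Countably many of these subsets cover the complex points of the stack, so finitely many do. It follows that $(E,\phi)$ has an adapted reduction of degree $\mu_M+\beta$. Here $\mu_M$ is the average of $\mu$ over $W_M$, and $\beta$ belongs to a finite subset of the span of the coroots of $M$. This finite set does not depend on $E$, $\phi$ or $\theta$.

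For $w\in W$ the coweight $w\theta$ is regular. So for large $\theta$, the polytope $\conv(W_Mw\theta)$ contains $(w\theta)_M+\beta$ for all the finitely many choices of $w$, $M$ and $\beta$. Writing $\mu$ as a convex combination $\sum_wc_w\,w\theta$, we get
\[
\mu_M+\beta=\sum_wc_w\big((w\theta)_M+\beta\big)\in\conv(W\theta).\qedhere
\]
\end{proof}

Fix such a $\theta$ and write $\cU=[Z/H]$. The $T$-bundles that induce points of $\cU$ have finitely many degrees, so they are parametrized by a compact variety. The corresponding map to $\cU$ lifts locally to $Z$. Hence there is a relatively compact semialgebraic open set $O\subset Z$ that meets the orbit of each of them.

The covectors on $Z$ that annihilate the $H$-orbits are the Higgs fields. Let $\cN\subset T^*Z$ be the closed cone of nilpotent ones. Lifting the family of Lemma \ref{lem:degenerate} to $Z$ near $0$, we obtain the following.

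\begin{corollary}\label{cor:contract}
The closure of every $H$-orbit in $\cN$ meets the zero section over $O$. In particular, $HO=Z$.
\end{corollary}

\subsection{Proof of Theorem \ref{thm:resolvent}}

We use the semiclassical calculus with Kohn--Nirenberg symbols, including its invariance under diffeomorphisms and the sharp G\aa rding inequality; see \cite[Appendix E]{DZ}. Put $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.

\emph{Step 1: a lift of $\Delta$.}
Composing local lifts with a partition of unity, we obtain for each $a\in\cD\cup\overline\cD$ a differential operator $\tilde a$ on $Z$ with $\iota\tilde a=a\iota$. The element $D_i^t-(-1)^{d_i}D_i$ of $\cD$ has order less than $d_i$. So we may choose the lifts of $D_i$ and $D_i^*$ to have complex conjugate principal symbols. Let $X_j$ run over a real basis of the Lie algebra of $H$. Since $\iota$ is $H$-invariant, $\iota X_j=0$. Thus
\[
L=\sum_i\big(\widetilde{D_i^*}\widetilde{D_i}\big)^{d/d_i}+\Big(-\sum_jX_j^2\Big)^d
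\]
satisfies $\iota L=\Delta\iota$. Its principal symbol $\sigma_L$ is nonnegative and vanishes exactly on $\cN$.

\emph{Step 2: a parametrix.}
Let $O'$ be a relatively compact open neighbourhood of $\overline O$. Since $HO=Z$, we can split a section supported in $\overline{O'}$ by a fixed partition of unity and move each piece into $O$ by a fixed element of $H$. This defines a linear map $\Pi$ with values in $\cE$ and with $\iota\Pi=\iota$. It is bounded for each norm $\|\cdot\|_{s,h}$, uniformly in $h$.

By Corollary \ref{cor:contract} and compactness of the cosphere bundle, the nonzero covectors in $\cN|_{\overline O}$ are covered by finitely many open cones $\Gamma_j\subset T^*O'$ for which there are $\tau_j\in H$ with
\[
\tau_j\Gamma_j\subset T^*O,\qquad|\tau_j\xi|\le\tfrac14|\xi|\quad(\xi\in\Gamma_j).
\]
Choose symbols $0\le q_j\le1$ of order zero, supported in $\Gamma_j\cap\{|\xi|\ge2\}$ and compactly supported in the base. We require that $\sum_jq_j=1$ for $|\xi|\ge3$ in a conic neighbourhood of $\cN|_{\overline O}$. On the support of $q_j$ we have
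\begin{equation}\label{eq:half}
\langle\tau_j\xi\rangle\le\tfrac12\langle\xi\rangle .
\end{equation}

Take $\varphi\in C_c^\infty(O')$ equal to $1$ near $\overline O$. If its support is close enough to $\overline O$, then
\[
\varphi\cdot\Big(1-\sum_jq_j\Big)\Big/(1+\sigma_L)
\]
is a symbol of order $-2d$. Let $A_h$ and $Q_{j,h}$ be quantizations of this symbol and of $q_j$. We choose their kernels so that all outputs are supported in $O'$ and those of $\tau_jQ_{j,h}$ are supported in $O$. For $f\in\cE$, the composition formula gives
\[
f=(1+h^{2d}L)A_hf+\sum_jQ_{j,h}f+hE_hf,
\]
where $E_h$ has order $-1$ uniformly in $h$. Define $K_h\colon\cE\to\cE$ by
\[
K_h=\sum_j\tau_jQ_{j,h}+h\Pi E_h .
\]
Then
\begin{equation}\label{eq:parametrix}
\iota(1-K_h)f=(1+h^{2d}\Delta)\,\iota\,\Pi A_hf .
\end{equation}

\emph{Step 3: contraction.}
The quantity $\|\tau_jQ_{j,h}f\|_{s,h}^2$ is the quadratic form of a semiclassical operator with principal symbol $\varrho_jq_j^2\langle\tau_j\xi\rangle^{2s}$. The positive function $\varrho_j$ comes from the action of $\tau_j$ on the line bundle and on the volume form, and it does not depend on $s$. By \eqref{eq:half} and the sharp G\aa rding inequality,
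\[
\|\tau_jQ_{j,h}f\|_{s,h}^2\le c\,4^{-s}\|f\|_{s,h}^2+C_sh\|f\|_{s-1/2,h}^2,
\]
with $c$ independent of $s$. So there is $s_0\ge1$ such that
\[
\|K_hf\|_{s,h}\le\tfrac14\|f\|_{s,h}+C_sh^{1/2}\|f\|_{s-1/2,h}\qquad(s\ge s_0,\ h\le1).
\]
Choose $h_*\le1$ so that $\|K_hf\|_{s_0,h}\le\frac12\|f\|_{s_0,h}$ for $h\le h_*$. For any $s\ge s_0$, interpolation gives
\[
\|K_hf\|_{s,h}\le\tfrac12\|f\|_{s,h}+C_s'\|f\|_{s_0,h}.
\]
By induction, $\|K_h^kf\|_{s,h}\le2^{-k}(1+2kC_s')\|f\|_{s,h}$ for $h\le h_*$.

Hence $\sum_kK_h^kf$ converges in $\cE$. It defines an inverse of $1-K_h$ that is bounded for each of these norms, uniformly in $h\le h_*$. By \eqref{eq:parametrix}, the theorem holds with $\lambda_*=h_*^{-2d}$ and $R_\lambda=\Pi A_h(1-K_h)^{-1}$.\qed

\section{Growth along the boundary}\label{sec:growth}

\subsection{A logarithmic lattice}

Let $X_0\subset X$ be an affine open set with \'etale coordinates $z_1,\dots,z_n$, such that the irreducible components of the boundary in $X_0$ are the divisors $z_i=0$ for $i\le q$. Finitely many such sets cover $X$. Put $\mathbf z=z_1\cdots z_q$. The frame $(dz_1\cdots dz_n)^{1/2}$, defined up to sign, identifies half-densities with functions. It also identifies $\Diff(X_0\cap\Omega)$ with the ring of ordinary differential operators.

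Let $\Diff_{\log}$ be the ring generated by $\cO(X_0)$, $\vartheta_i$ $(i\le q)$ and $\partial_i$ $(i>q)$. Put
\[
\cM=\Diff_{\log}\cdot\,\cD\subset\Diff(X_0\cap\Omega),\qquad
\cM_0=\bigoplus_{j=1}^r(\cO(X_0)\otimes\cD)\,e_j .
\]
By \eqref{eq:free}, we have $\cM[1/\mathbf z]=\cM_0[1/\mathbf z]$.

\begin{lemma}\label{lem:coherent}
We have $\cM\subset\mathbf z^{-l}\cM_0$ for some $l$. In particular, $\cM$ is finitely generated over $\cO(X_0)\otimes\cD$.
\end{lemma}

\begin{proof}
For each $l$, consider the set of $\chi\in\Op$ for which the image of $\cM$ in $\cV_\chi(X_0\cap\Omega)$ lies in the image of $\mathbf z^{-l}\cM_0$. This set is Zariski closed. Since $\cV_\chi|_\Omega$ is a regular connection, its section $1$ lies in a coherent lattice stable under $\Diff_{\log}$ \cite{De}. So these countably many closed sets cover $\Op(\C)$, and one of them is all of $\Op$.
\end{proof}

\subsection{Exponents of eigenfunctions}

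Consider one boundary component $Y=\{z_1=0\}$, and a point of $Y$ on no other component. Write $z=z_1$ and $y=(z_2,\dots,z_n)$. By a \emph{solution for $\chi$} we mean a multivalued holomorphic function $\phi$ with $a\phi=\chi(a)\phi$ for all $a\in\cD$. By regularity, near our point every solution is a convergent series of terms $z^\alpha(\log z)^kc(y)$. The integers $k$ are bounded, and the \emph{exponents} $\alpha$ lie in finitely many sets of the form $\alpha_0+\Z_{\ge0}$.

\begin{lemma}\label{lem:exponents}
For every $j$, the exponents of all solutions for $\chi_j$ are real and greater than $-1/2$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_j=\iota f$. The map $(P,P')\mapsto P\overline{P'}\psi$ is a flat pairing between $\cV_{\chi_j}$ and $\overline{\cV_{\chi'}}$ for some $\chi'$. So locally $\psi=\sum_i\phi_i\overline{\phi_i'}$, where the $\phi_i$ are solutions for $\chi_j$ and the $\phi_i'$ are solutions for $\chi'$. In a shortest such expression, both families are linearly independent. The span of the $\phi_i$ is then determined by $\psi$, so it is stable under monodromy. By Theorem \ref{thm:known}(2), it is the space of all solutions for $\chi_j$.

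Let $\alpha$ be an exponent of some $\phi_i$. Since $\psi$ is single-valued, it is a series of terms
\[
z^{\alpha'}\bar z^{\beta'}p_{\alpha'\beta'}(\log|z|,y),\qquad\alpha'-\beta'\in\Z,
\]
where $p_{\alpha'\beta'}$ is polynomial in its first argument. Since the $\phi_i'$ are linearly independent, $p_{\alpha\beta}\neq0$ for some $\beta$. Put $m=\alpha-\beta$ and
\[
I(s)=\int\psi\;|z|^{2s}\bar z^{\,m}\varphi_0(|z|^2)\varphi_1(y)\,|dz\,dy|^2 .
\]
Here $\varphi_0,\varphi_1$ are test functions with small support, and $\varphi_0=1$ near $0$. Integrating term by term in polar coordinates shows that $I$ continues meromorphically. For a suitable $\varphi_1$, it has a pole at $s=-1-\alpha$.

We now locate the poles using $\psi=\iota f$. Choose a proper birational map $\widetilde Z\to Z$ such that $\pi^{-1}\Omega\to\Omega$ extends to a morphism $\widetilde Z\to X$, and such that $\widetilde Z\setminus\pi^{-1}\Omega$ is a simple normal crossing divisor. In local coordinates $w$ on $\widetilde Z$, the function $z$ is a unit times $\prod_iw_i^{n_i}$ with $n_i\ge0$. The product of $(dz\,dy)^{1/2}$ with a frame of $\cL$ is a unit times $\prod_iw_i^{\mu_i-1}dw$ with $\mu_i\in\frac12\Z$.

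The half-density $|z|^{-1}\big|\log|z|\big|^{-3/4}|dz\,dy|$ is square integrable near our point. So its product with the orbital integral of any nonnegative test section is integrable there. Pulling back to $\widetilde Z$, we find that $2\mu_i>n_i$ for all $i$.

For large $\operatorname{Re}s$, the function $I(s)$ is a finite sum of integrals
\[
\int\prod_iw_i^{n_is+\mu_i-1}\,\bar w_i^{\,n_i(s+m)+\mu_i-1}F(w,s)\,|dw|^2,
\]
where $F$ is a test function in $w$ depending holomorphically on $s\in\C$. Repeated integration by parts in the holomorphic variables $w_i$ with $n_i>0$ continues these integrals. Poles can occur only where $n_is+\mu_i\in\Z_{\le0}$ for such an $i$. So every pole of $I$ is real and less than $-1/2$. Hence $\alpha$ is real and greater than $-1/2$.
\end{proof}

\subsection{Independence of the oper}

\begin{lemma}\label{lem:dense}
A polynomial in $\chi$ and $\bar\chi$ that vanishes at every $\chi_j$ is zero.
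\end{lemma}

\begin{proof}
Substitute $D_i$ and $D_i^*$ into the polynomial. This gives an element $a\in\cA$ that kills every $\psi_j$, and so does $a^*$. For $u\in C_c^\infty(\Omega)$ we get $(au,\psi_j)=0$ for all $j$. Thus $a$ is the zero operator. The symbols of the $D_i$ and $D_i^*$ are algebraically independent, so the polynomial is zero.
\end{proof}

\begin{proposition}\label{prop:b}
There is a monic polynomial $b$, whose roots are real and greater than $-1/2$, such that $b(\vartheta_i)\cM\subset z_i\cM$ for all $i\le q$.
\end{proposition}

\begin{proof}
It suffices to treat $i=1$ and then multiply the polynomials. Put $\vartheta=\vartheta_1$. The module $\cM$ is finitely generated and torsion-free. So it is locally free on an open set $U\subset X_0\times\Op$ that meets $Y\times\Op$, and we may assume that $U$ avoids the other boundary components. Left multiplication by $\vartheta$ on $\cM/z\cM$ is linear over $\cO(Y)\otimes\cD$. Let $b_0$ be its characteristic polynomial on $U\cap(Y\times\Op)$. The coefficients of $b_0$ are rational functions on $Y\times\Op$.

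Suppose that $(y,\chi_j)\in U\cap(Y\times\Op)$. Choose elements $m_k\in\cM$ that form a basis near this point, and a basis $\phi_i$ of the solutions for $\chi_j$. Then $\Phi=(m_k\phi_i)$ is a fundamental matrix of a logarithmic connection, so $\Phi^{-1}$ has moderate growth on sectors. By Lemma \ref{lem:exponents}, all exponents of $\Phi$ are real and greater than $-1/2$. Hence, for any $M$, there is a monic polynomial $b'$ with roots of this kind such that $b'(\vartheta)\Phi=O(|z|^M)$ on sectors. The matrix that expresses the elements $b'(\vartheta)m_k$ in the basis $(m_k)$ at $\chi_j$ is $(b'(\vartheta)\Phi)\Phi^{-1}$. For large $M$ it vanishes on $z=0$. Thus the roots of $b_0$ at $(y,\chi_j)$ are roots of $b'$.

In particular, each coefficient $c$ of $b_0$ is real at all these points. A real-valued holomorphic function of $y$ is constant. So, by Lemma \ref{lem:dense}, $c$ does not depend on $y$. Write $c=c_1/c_2$ with $c_1,c_2\in\cD$. The polynomial $c_1\bar c_2-\bar c_1c_2$ vanishes at all $\chi_j$ outside a proper algebraic subset of $\Op$, so it is zero by Lemma \ref{lem:dense}. Hence $c$ is real wherever it is defined, and is therefore constant. We conclude that $b_0$ has constant coefficients, and that its roots are real and greater than $-1/2$.

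By the Cayley--Hamilton theorem, $b_0(\vartheta)\cM\subset z\cM$ at the generic point of $Y\times\Op$. Put $b(x)=\prod_{k=0}^{M-1}b_0(x-k)$. Then $b(\vartheta)\cM\subset z^M\cM$ at that point. Since $\cM_0$ is free, Lemma \ref{lem:coherent} gives
\[
b(\vartheta)\cM\subset\cM\cap z^M\mathbf z^{-l}\cM_0 .
\]
By the Artin--Rees lemma, the right side lies in $z\cM$ for large $M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:growth} and Corollary \ref{cor:eigen}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
We work on a relatively compact coordinate polydisc in $X_0$, on which the boundary is $z_1\cdots z_q=0$ after renumbering. Finitely many such polydiscs cover $X$. Let $\cF(u)$ be the span of the functions $\varphi\cdot m\overline{m'}u$, where $m,m'\in\cM$ and $\varphi$ is a test function on the polydisc. It is stable under logarithmic operators. In the estimates below, the implied constant for a given expression $\varphi\cdot m\overline{m'}u$ is a finite sum $\sum_\nu\|\rho^Na_\nu u\|$, with $a_\nu$ independent of $u$.

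\emph{Step 1: a uniform exponent.}
Let $r_0$ be the largest order of the $e_j$. By \eqref{eq:free}, every derivative $\partial^\alpha\bar\partial^\beta u$ is a finite sum of terms $P(au)$. Here $a\in\cA$, and $P$ has order at most $2r_0$ and coefficients that grow moderately, together with their derivatives. Consider a ball about $x$ whose radius is a small multiple of $\rho(x)$. On this ball, each derivative of $u$ is therefore bounded in $H^{-2r_0}$ by a power of $\rho(x)^{-1}$. By the Sobolev embedding, each derivative of $u$ has moderate growth, with an exponent that is also valid for $au$, for every $a\in\cA$.

Now choose finitely many generators of $\cM$ over $\cO(X_0)\otimes\cD$, using Lemma \ref{lem:coherent}. They involve only finitely many derivatives. So there are $\gamma_1,\dots,\gamma_q$ such that
\begin{equation}\label{eq:bound}
v=O\Big(\prod_{i\le q}|z_i|^{\gamma_i}\Big)\qquad\text{for all }v\in\cF(u).
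\end{equation}

\emph{Step 2: improving the exponent.}
By Proposition \ref{prop:b}, and because $\vartheta_i\varphi=z_i\partial_i\varphi$, we have
\begin{equation}\label{eq:bF}
b(\vartheta_i)\cF(u)\subset z_i\cF(u),\qquad b(\bar\vartheta_i)\cF(u)\subset\bar z_i\cF(u).
\end{equation}
Choose a monic polynomial $\mathbf b$, whose roots are sums of two roots of $b$, such that $\mathbf b(x+x')$ lies in the ideal $(b(x),b(x'))$. Choose $\eta>0$ so that all roots of $\mathbf b$ exceed $2\eta-1$, for each of the finitely many sets $X_0$. With $r_i=|z_i|$ we have $r_i\partial_{r_i}=\vartheta_i+\bar\vartheta_i$. Hence
\[
\mathbf b(r_i\partial_{r_i})\cF(u)\subset z_i\cF(u)+\bar z_i\cF(u).
\]
If a function $v$ vanishes for large $r$ and $(r\partial_r-\beta)v=O(r^\gamma)$ with $\gamma<\beta$, then $v=O(r^\gamma)$, by integrating $\partial_r(r^{-\beta}v)$ inwards. Apply this to each factor of $\mathbf b$. We see that \eqref{eq:bound} remains true when $\gamma_i$ is replaced by $\min(\gamma_i+1,2\eta-1)$ and the other exponents are kept. After finitely many steps, all the $\gamma_i$ equal $2\eta-1$. This proves (1).

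\emph{Step 3: symmetry.}
Let $a\in\cD$. Since $\Omega$ is affine, the density $w=(au)u'-u(a^tu')$ is a finite sum of terms $L_\xi\big((Pu)(P'u')\big)$, with $\xi$ an algebraic vector field and $P,P'\in\Diff(\Omega)$. It is integrable by (1). Locally, let $\cG$ be the span of the products of an element of $\cF(u)$ with an element of $\cF(u')$. These products are integrable by Step 2. By \eqref{eq:bF} and the Leibniz rule, $\mathbf b(\bar\vartheta_i)\cG\subset\bar z_i\cG$. Hence the densities $(Pu)(P'u')$ are admissible, and $\int w=0$ by Lemma \ref{lem:stokes}. The hypothesis on $u$ and $u'$ is stable under $\cA$ and under complex conjugation, so (2) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:eigen}]
Shrink $\Omega$ so that the eigenvector $u$ is defined on it. As in the proof of Lemma \ref{lem:exponents}, $u$ is locally a finite sum $\sum_i\phi_i\overline{\phi_i'}$, where the $\phi_i$ and $\phi_i'$ are solutions of regular connections. So $\rho^Nu\in L^2$ for some $N$. Every $au$ is a multiple of $u$, so the hypothesis of Theorem \ref{thm:growth} holds. In Section \ref{sec:deduce} we showed that this implies $u\in\cH^\infty=\iota(\cS)$.
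\end{proof}

\section*{Appendix: Proof of Lemma \ref{lem:stokes}}

Let $\rho$ be the norm of an equation of $Y$ for some smooth metric. We first show that, for an admissible density $v$ with relatively compact support, $\int\rho^{2s}v$ continues holomorphically from large $\operatorname{Re}s$ to a half-plane $\operatorname{Re}s>-\epsilon$. By a partition of unity, it suffices to treat integrals
\[
I(s)=\int\prod_{i\le q}|z_i|^{2s}z_i^{-m}\bar z_i^{\,l_i}\cdot F(z,s)\,v_0\,|dz|^2 .
\]
Here $l_i\ge0$, $v_0\in\cG$, and $F$ is a test function depending holomorphically on $s\in\C$. The function $\mathbf b(\bar\vartheta_i)(Fv_0)$ is $\bar z_i$ times a finite sum of products of the same form as $Fv_0$. For large $\operatorname{Re}s$, integration by parts therefore expresses $\mathbf b(-s-l_i-1)I(s)$ as a finite sum of such integrals, with $l_i$ replaced by $l_i+1$. The roots of $\mathbf b$ exceed $-1$, so there is $\epsilon\in(0,\frac12)$ such that $\mathbf b(-s-l_i-1)\ne0$ whenever $\operatorname{Re}s>-\epsilon$ and $l_i\ge0$. After finitely many steps all the $l_i$ exceed $m$, and the integrals converge on this half-plane. This proves the assertion.

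For large $\operatorname{Re}s$, Stokes' theorem gives
\[
\int\rho^{2s}w=-s\sum_j\int\rho^{2s}\,\xi_j(\log\rho^2)\,v_j .
\]
Locally, $\xi_j(\log\rho^2)$ is a smooth function divided by a power of $z_1\cdots z_q$. So the densities $\xi_j(\log\rho^2)v_j$ are admissible, and the right side continues holomorphically to $\operatorname{Re}s>-\epsilon$, where it vanishes at $s=0$. The left side is holomorphic for $\operatorname{Re}s>0$ and tends to $\int w$ as $s\downarrow0$, by dominated convergence. Hence $\int w=0$.\qed

\end{document}
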